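\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
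\newcommand{\cT}{{\mathcal T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tz}{\tilde z}
\newcommand{\tb}{\tilde\beta}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Rubin's conjecture for almost all twists]{Rubin's variant of the
$2$-adic Birch and Swinnerton-Dyer conjecture for almost all curves of
rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among the CM elliptic curves over $\bQ$ with good ordinary reduction at
$2$ and root number $+1$, we prove that $100\%$ have the simple zero
that Rubin predicted for the Katz $2$-adic $L$-function outside its
range of interpolation. No height pairing is assumed to be
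non-degenerate. We show more generally that the regulator in the
leading term cannot concentrate on any compact set of Haar measure zero.
\end{abstract}

\maketitle

\section{Introduction}

Consider an elliptic curve $E/\bQ$ with complex multiplication by the
maximal order of an imaginary quadratic field $K$, and a prime
$p=\fp\fp^*$ at which $E$ is good and ordinary. The primes $2$ and $3$
are allowed. Let $\psi$ and $\psi^*$ be the characters of $G_K$ on the
$\fp$-adic and $\fp^*$-adic Tate modules of $E$, and let $\cL_\fp$ be
Katz's two-variable $p$-adic $L$-function \cite[II.4.14]{dS}. Put
$$
L_\fp(s):=\cL_\fp(\psi\langle\psi\rangle^{s-1}),\qquad
L_\fp^*(s):=\cL_\fp(\psi^*\langle\psi^*\rangle^{s-1}),
$$
where $\langle\ \rangle$ is the projection onto $1+2p\bZ_p$. By
interpolation, $L_\fp(1)$ is a non-zero multiple of $L(E,1)$. The
interpolation formula does not apply to any value of $L_\fp^*$.

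If $E(\bQ)$ has rank $r\geq1$, Rubin's conjecture \cite{R}, \cite{R1}
says that $L_\fp^*$ vanishes to order $r-1$ at $s=1$. For $r=0$ he
suggested that the order should be $1$ \cite[p.~74]{R1}. Agboola
\cite[Theorem A]{A1} deduced this, for $p>3$, from the hypothesis that
a height pairing on certain restricted Selmer groups is non-degenerate,
and he found the leading coefficient up to a unit. In
\cite[Theorem A]{A2}, again for $p>3$, he made the formula exact. That
theorem also asserts that the pairing is non-degenerate whenever
$L(E,1)\neq0$. We are unable to justify a step in the argument outlined
there (see Remark \ref{R:gap}), and we do not use the assertion. There
are generic non-vanishing theorems for heights and derivatives in
anticyclotomic families, due to Rubin (in the appendix to \cite{AH})
and to Burungale and Disegni \cite{BD}, but these give no information
at a prescribed character such as $\psi^*$.

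Here we take $p=2$, a prime excluded from \cite{A1} and \cite{A2}, and
we dispense with the non-degeneracy hypothesis for almost all curves.
In this case $K=\bQ(\sqrt{-7})$. Let $A$ be the curve $X_0(49)$, with
equation
$$
y^2=x(x^2+21x+112).
$$
Every CM curve over $\bQ$ that is good and ordinary at $2$ is isogenous
to the quadratic twist $A^d$ for a unique squarefree $d\equiv1\pmod 4$
prime to $7$, and its root number is the sign of $d$. We write $\cD$
for the set of positive such $d$. Densities are natural densities
relative to $\cD$.

When the Selmer group $\Sel_{p^\infty}(E/\bQ)$ is finite, we define a
regulator $\cR(E)\in\bQ_p$ (Definition \ref{D:reg}). It is the height
of a generator of the restricted Selmer group, normalised by its
localisation at $p$.

\begin{Thm}\label{T:A}
Let $p=2$. For all $d\in\cD$ outside a set of density zero, the curve
$E=A^d$ satisfies $L(E,1)\neq0$ and $\cR(E)\neq0$, and
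$$
\ord_{s=1}L_\fp^*(s)=1,\qquad
\lim_{s\to1}\frac{L_\fp^*(s)}{s-1}=c_\fp\cdot L_\fp(1)\cdot\cR(E),
$$
where $c_\fp$ is the non-zero local constant \eqref{E:const}.
\end{Thm}

This follows from a stronger statement about the distribution of the
regulator. Let $\vol$ be the Haar measure on $\bQ_2$ with
$\vol(\bZ_2)=1$.

\begin{Thm}\label{T:B}
For every $\eta>0$ there is a constant $C_\eta$ with the following
property. If $\Omega\subset\bQ_2$ is compact, then the set of $d\in\cD$
for which $\cR(A^d)$ is undefined or lies in $\Omega$ has upper density
at most
$$
\eta+C_\eta\vol(\Omega).
$$
\end{Thm}

These theorems fall short of Rubin's prediction for every curve and
every prime. We do not show that the exceptional set is empty. The
method also requires $p=2$, because it depends on quadratic characters
being trivial modulo $p$.

The idea of comparing twists along a product of sets of primes is due
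to Smith \cite{S1}, and the fields in Section \ref{S:equi} are forms of
his governing expansions. We use his theorem on Selmer ranks \cite{S2}
as an input. It does not control $\cR(A^d)$, which is a quadratic
function of a cohomology class that is not a Selmer class. We compute
the variation of the binary digits of $\cR(A^d)$ by a reciprocity law
with values in a Heisenberg group. Each sufficiently deep digit turns
out to be governed by a Magnus coefficient of a Frobenius element, that
is, by an arithmetic Milnor invariant in the spirit of \cite{Mor}.

Section \ref{S:reg} defines the regulator and relates it to $L_\fp^*$,
for any $p$. Sections \ref{S:box} and \ref{S:sel} arrange the twists in
boxes and describe their cohomology by linear equations. In Section
\ref{S:ram} we find primes at which the relevant cocycles have
prescribed ramification. The formula for the variation of the regulator
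is proved in Section \ref{S:var}, and the equidistribution of the
resulting symbol in Section \ref{S:equi}. Section \ref{S:proof}
contains the proofs of Theorems \ref{T:A} and \ref{T:B}.
\medskip

\noindent{\bf Notation and conventions.}
For a place $v$ of $\bQ$, $G_v$ is a decomposition group; $G_p$ is fixed
and lies above $\fp$. We write $\chi$ for the $p$-adic cyclotomic
character, and $\kappa:=q_p^{-1}\log_p\chi$, where $q_2=4$ and $q_p=p$
for odd $p$. Cocycles are continuous, global cocycles are ramified at
finitely many primes, and $\partial x(g):=(g-1)x$. Throughout,
$\epsilon^2=0$. Quadratic characters are written additively when
convenient.

\section{The regulator and the leading term}\label{S:reg}

In this section $p$ is any good ordinary prime. Put $V:=V_p(E)$, and
let $\omega:V\times V\to\bQ_p(1)$ be the Weil pairing. We fix a basis
of $\bZ_p(1)$. As a $G_K$-module, $V=V^+\oplus V^-$ with characters
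$\psi$ and $\psi^*$, and $V$ is induced from $V^+$. We have
$H^1(G_v,V)=0$ for $v\neq p$. The groups $H^0(G_p,V)$ and $H^2(G_p,V)$
vanish, and each $H^1(G_p,V^\pm)$ is a line. The image of the local
Kummer map is $H^1(G_p,V^+)$.

\begin{lemma}\label{L:line}
If $\Sel_{p^\infty}(E/\bQ)$ is finite, then localisation maps
$H^1(\bQ,V)$ isomorphically onto $H^1(G_p,V^-)$.
\end{lemma}

\begin{proof}
We argue as in \cite{PR}. The Tate pairing on $H^1(G_p,V)$ is symmetric
and non-degenerate, and its only isotropic lines are $H^1(G_p,V^\pm)$.
By Poitou--Tate duality the image of $H^1(\bQ,V)$ is its own orthogonal
complement, so it is one of these lines. By hypothesis no non-zero
global class localises into $H^1(G_p,V^+)$.
\end{proof}

By Shapiro's lemma, $H^1(\bQ,V)$ is then the restricted Selmer group of
\cite{A1}, tensored with $\bQ_p$.

Let $H:=\bQ_p(1)\times V$ be the Heisenberg group, with law
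$$
(t,x)(t',x')=(t+t'+\tfrac12\omega(x,x'),\,x+x').
$$
A \emph{Heisenberg lift} of a global cocycle $z$ with values in $V$ is
a continuous homomorphism $\pi:G_\bQ\to H\rtimes\GL(V)$ of the form
$\pi(g)=(t(g),z(g))\cdot g$, such that inertia at each prime
$\ell\neq p$ has finite image. Thus
\begin{equation}\label{E:t}
t(gh)=t(g)+\chi(g)t(h)+\tfrac12\omega(z(g),gz(h)).
\end{equation}

Such a lift exists. The class of $\omega(z\cup z)$ is locally trivial
away from $p$, hence trivial, so \eqref{E:t} has a solution. On
$G_\ell$ we may conjugate $z$ to zero. Then $t$ becomes a cocycle, and
subtracting a multiple of the Kummer cocycle of $\ell$ makes it vanish
on inertia. The function $t$ is unique up to coboundaries and multiples
of the Kummer cocycle of $p$. The lift is unramified at good primes
other than $p$.

\begin{definition}\label{D:reg}
Fix a cocycle $\zeta:G_p\to V^-$ with non-zero class. If
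$\Sel_{p^\infty}(E/\bQ)$ is finite, Lemma \ref{L:line} gives a unique
global cocycle $z_E$ with $z_E|_{G_p}=\zeta$. Choose a Heisenberg lift,
with central coordinate $t_E$. Since $V^-$ is isotropic, $t_E|_{G_p}$
is a cocycle, and we set
$$
\cR(E):=\inv_p(t_E\cup\kappa).
$$
This is independent of the lift, because $\log_p(p)=0$. \qed
\end{definition}

This is the construction of heights by mixed extensions \cite{N}, with
the roles of $V^+$ and $V^-$ exchanged.

To a cocycle $z$ we attach modules $W_z:=\bQ_p(1)\oplus V$ and
$W_z^*:=V\oplus\bQ_p$, with actions
$$
g(s,x)=(\chi(g)s+\omega(z(g),gx),\,gx),\qquad
g(y,k)=(gy+kz(g),\,k).
$$
The first action is conjugation by $\pi(g)$ on $H$. The pairing
$\langle(s,x),(y,k)\rangle=ks+\omega(x,y)$ into $\bQ_p(1)$ is
equivariant. Let $g$ act on $V[\epsilon]$ as $(1+\epsilon\kappa(g))g$.
If $\phi=z+\epsilon\tz$ is a cocycle with values in $V[\epsilon]$, then
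direct substitution shows that
$$
\phi^\dagger:=(\kappa z-\tz,\ \kappa)
$$
is a cocycle with values in $W_z^*$.

\begin{lemma}\label{L:height}
Let $\phi=z_E+\epsilon\tz$ be a global cocycle, and let $\tz^+$ be the
$V^+$-component of $\tz|_{G_p}$. Then $\tz^+$ is a cocycle, and
$\inv_p\omega(\zeta\cup\tz^+)=2\cR(E)$.
\end{lemma}

\begin{proof}
The first claim holds because $\zeta$ has no $V^+$-component. By
\eqref{E:t}, $(2t_E,z_E)$ is a cocycle with values in $W_{z_E}$. For
$\ell\neq p$ its class is trivial on inertia, where it factors through
a finite group. As $H^1(G_\ell,W_{z_E})=H^1(G_\ell,\bQ_p(1))$ contains
no non-zero unramified class, it is trivial on $G_\ell$. Reciprocity
now gives $\inv_p((2t_E,z_E)\cup\phi^\dagger)=0$. On $G_p$ the cocycle
is the sum of the cocycles $(2t_E,0)$ and $(0,\zeta)$. These contribute
$2\cR(E)$ and $-\inv_p\omega(\zeta\cup\tz^+)$.
\end{proof}

We recall what is needed about elliptic units. For
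$\lambda\in\Hom(G_K,\bQ_p)$, let $V^+_\lambda$ be $V^+[\epsilon]$ with
the action $\psi(1+\epsilon\lambda)$. The norm-coherent elliptic units
give a class $c_\lambda\in H^1(K,V^+_\lambda)$. For
$\fq\in\{\fp,\fp^*\}$, Coleman's map gives a $\bC_p[\epsilon]$-linear
isomorphism
\begin{equation}\label{E:col}
\Col_\fq:H^1(K_\fq,V_\lambda^+)\otimes\bC_p\xrightarrow{\sim}
\bC_p[\epsilon],\qquad
\Col_\fq(c_\lambda)=\cL_\fq(\psi^*(1-\epsilon\lambda)).
\end{equation}
This is the construction of $\cL_\fq$ in
\cite[I.3.7, II.4.12, II.4.14]{dS}, specialised to first order at
$\psi^*$; for $p=2$ see also \cite{Mu}. The specialised map is an
isomorphism because $\psi^*$ is neither trivial nor cyclotomic at
$\fq$. We take the choices made at $\fp^*$ to be conjugate to those at
$\fp$, so that $\cL_{\fp^*}(\psi^*)=L_\fp(1)$.

Shapiro's lemma identifies the localisations at $\fp$ and $\fp^*$ with
the $V^+$- and $V^-$-components at $p$. Let
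$\zeta^\vee\in H^1(G_p,V^+)$ satisfy
$\inv_p\omega(\zeta\cup\zeta^\vee)=1$. Using the maps \eqref{E:col}
modulo $\epsilon$, put
\begin{equation}\label{E:const}
c_\fp:=-q_p\Col_\fp(\zeta^\vee)/\Col_{\fp^*}(\zeta)\neq0.
\end{equation}
For $p>3$, the next result is a form of \cite[Theorem A(b)]{A2}.

\begin{proposition}\label{P:leading}
Suppose that $L(E,1)\neq0$ and that $\Sel_{p^\infty}(E/\bQ)$ is finite.
Then $L_\fp^*(1)=0$ and $(L_\fp^*)'(1)=c_\fp L_\fp(1)\cR(E)$.
\end{proposition}

\begin{proof}
Since $L_\fp(1)\neq0$, the localisation $c_\lambda^-$ at $\fp^*$
generates its local cohomology group. Write $c_\lambda^+$ for the
localisation at $\fp$. If $\lambda$ is anticyclotomic, the module
induced from $V_\lambda^+$ has determinant $\chi$, so it is self-dual.
Reciprocity applied to $c_\lambda\cup c_\lambda$ gives
$2\inv_p(c_\lambda^+\cup c_\lambda^-)=0$, whence $c_\lambda^+=0$. Thus
$\cL_\fp$ and its anticyclotomic derivative vanish at $\psi^*$.

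Now write $c_\kappa=\mu\cdot[z_E+\epsilon\tz]$, with
$\mu=L_\fp(1)/\Col_{\fp^*}(\zeta)$. By \eqref{E:col} and Lemma
\ref{L:height}, the derivative of $\cL_\fp$ at $\psi^*$ in the
direction $\kappa$ is $-2\mu\cR(E)\Col_\fp(\zeta^\vee)$. The result
follows because $\log_p\psi^*-\frac12q_p\kappa$ is anticyclotomic.
\end{proof}

\begin{remark}\label{R:gap}
The argument for non-degeneracy outlined in \cite[\S1]{A2} is that the
elliptic unit class is non-torsion, and that this is possible only if
$(L_\fp^*)'(1)\neq0$. We do not see why the second statement should
hold. Let $\Lambda$ be the Iwasawa algebra of $K(E[\fp^{*\infty}])/K$
localised at $\psi^*$, with uniformiser $\vartheta$, and put
$n=\ord_{s=1}L_\fp^*(s)$. If $L(E,1)\neq0$, the semi-local units at
$\fp$ modulo the global units give the module $\Lambda/\vartheta^n$.
The class of \cite[\S9]{A1} is obtained by dividing the elliptic unit
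by $\vartheta$. It therefore corresponds to $\vartheta^{n-1}$, which is
non-zero in this module for every $n\geq1$. \qed
\end{remark}

\section{Boxes of twists}\label{S:box}

From now on $p=2$, $T:=T_2(A)$ and $V:=V_2(A)$, with Galois action
$\rho$. We regard $V_2(A^d)$ as $V$ with the action
$\rho_d:=\rho\otimes\chi_d$, and we give $V$ the norm whose unit ball
is $T$. The restriction of $\rho_d$ to $G_2$ depends only on $d$ modulo
$8$, and we use one cocycle $\zeta$ for each of the two classes. We
abbreviate $z_{A^d}$, $t_{A^d}$, $\cR(A^d)$ to $z_d$, $t_d$, $\cR(d)$.

Let $X\to\infty$, and put $n:=\log\log X$. Cut $(\exp(n^{10}),\infty)$
into consecutive intervals $(y,\,y+y/\log X]$. A \emph{box} is a set
$$
\cB=\Bigl\{d_0\prod_{i\in\cI}\ell_i:\ \ell_i\in P_i\Bigr\}\subset\cD .
$$
Here no prime factor of $d_0$ exceeds $\exp(n^{10})$, each $P_i$
consists of the primes in one of our intervals and in one invertible
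class modulo $56$, and the intervals are distinct. The prime number
theorem gives $|P_i|\gg y/(\log X)^2$ if $P_i$ lies in the interval
beginning at $y\leq X$. Put $X_1:=\exp((\log X)^{1/5})$. We call $i$
\emph{low} if $P_i\subset[\exp((\log X)^{1/10}),X_1]$, and \emph{high}
if $P_i\subset[\exp((\log X)^{1/2}),X]$.

\begin{lemma}\label{L:box}
Apart from $o(X)$ elements, $\cD\cap[1,X]$ is a disjoint union of boxes
with the following properties.

(a) We have $d_0\leq\exp(n^{11})$, and $d_0$ has $o(n)$ prime factors.

(b) Each invertible class modulo $56$ occurs for $(1/24+o(1))n$ indices,
of which $\gg n$ are low and $\gg n$ are high.

(c) No quadratic Dirichlet $L$-function of conductor dividing $56d_0$
vanishes on $[1-c/n^{12},1]$, where $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Only $O(nX/\log X)$ integers up to $X$ have two prime factors in one
interval. Properties (a) and (b) hold for almost all $d$ by the
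inequalities of Markov and Tur\'an--Kubilius. The members of such a box
differ by a factor $1+o(1)$, so we may discard the boxes not contained
in $[1,X]$. By the Landau--Page theorem, at most one primitive
character of conductor at most $\exp(n^{12})$ has a zero as in (c). Its
conductor tends to infinity with $X$, so it divides $56d$ for only
$o(X)$ values of $d$.
\end{proof}

We fix such a box $\cB$. Let $G$ be the Galois group of the maximal
pro-$2$ extension of $\bQ$ unramified outside $\infty$ and the primes
up to $X$. Choose a complex conjugation $\tau_\infty$ and an inertia
element $\tau_2\in G_2$ with $\chi(\tau_2)=5$. For odd $\ell\leq X$,
choose a generator $\tau_\ell$ of inertia and a Frobenius $\sigma_\ell$
in some decomposition group at $\ell$. The $\tau_v$ generate $G$
minimally; the dual characters are those of $\bQ(\sqrt{-1})$,
$\bQ(\sqrt2)$ and the fields $\bQ(\sqrt\ell)$.

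Let $F$ be the free pro-$2$ group on the $\tau_v$. Lift to $F$ the
$\sigma_\ell$, and also generators $\gamma_1,\gamma_2,\gamma_3$ of the
image of $G_2$. As $H^2(G,\bF_2)$ injects into the sum of the local
Brauer groups at $v\neq2$, the kernel of $F\to G$ is normally generated
by
\begin{equation}\label{E:rel}
\tau_\infty^2\qquad\text{and}\qquad
r_\ell:=\sigma_\ell\tau_\ell\sigma_\ell^{-1}\tau_\ell^{-\ell}
\quad(\ell\text{ odd});
\end{equation}
see \cite[Chapters 6 and 11]{K}. Until Section \ref{S:equi}, our
results hold uniformly for all of these choices.

Let $\Sigma$ be the disjoint union of $\cI$ and the set of primes
dividing $7d_0$. Let $F_0$ be the free pro-$2$ group on symbols
$\tau_v$, for $v\in\{\infty,2\}\cup\Sigma$. Each $d\in\cB$ identifies
$\Sigma$ with the set of primes dividing $7d$. It thereby defines a
surjection $p_d:F\to F_0$, which kills $\tau_\ell$ for $\ell\nmid14d$.
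We write $\sigma_v(d)$, for $v\in\Sigma$, and $\gamma_k(d)$ for the
images under $p_d$ of the corresponding elements of $F$.

We have $\rho_d=\rho_0\circ p_d$, where $\rho_0$ does not depend on $d$:
it sends $\tau_v$ to $\rho(\tau_v)$ for $v=\infty,2,7$, and all other
generators to $-1$. The characters $\chi$ and $\kappa$ likewise come
from $F_0$. Since $\rho(\tau_7)^2=-1$, the operator $\tau_v-1$ on $V$
has an inverse of norm at most $2$ for every $v\in\Sigma$.

A cocycle on $F_0$ may take arbitrary values on the generators, and we
identify it with the list of these values. Let $Z$ be the space of
cocycles $z:F_0\to V$ with $z(\tau_\infty^2)=0$, with the supremum
norm. It has dimension $2|\Sigma|+3$. For $v\in\Sigma$ put
\begin{equation}\label{E:defect}
\delta_v^d(z):=z(\sigma_v(d))-(\sigma_v(d)-1)(\tau_v-1)^{-1}z(\tau_v),
\end{equation}
and define $\Delta_d:Z\to V^\Sigma$ and $\Lambda_d:Z\to V^3$ by
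$$
\Delta_dz:=(\delta_v^d(z))_v,\qquad\Lambda_dz:=(z(\gamma_k(d)))_k .
$$

After subtracting a coboundary, $z$ takes the values $0$ and
$\delta_v^d(z)$ at $\tau_v$ and $\sigma_v(d)$. Its value on the
corresponding relation is then $(1-\tau_v^\ell)\delta_v^d(z)$. Hence
$z\circ p_d$ factors through $G$ if and only if $\Delta_dz=0$, and
every global cocycle for $\rho_d$ arises in this way. The same holds
for $V[\epsilon]$, with $\Delta_d$ replaced by a map
$\Delta_d+\epsilon\Delta_d'$ on $Z[\epsilon]$, where
$\|\Delta_d'\|\leq2$.

\section{Selmer groups}\label{S:sel}

Let $A_0$ be the quotient of $A$ by its rational point of order two.
From the equation of $A$ we have $\bQ(A[2])=\bQ(\sqrt{-7})$ and
$\bQ(A_0[2])=\bQ(\sqrt7)$. The $2^\infty$-Selmer corank of $A^d$ is
even for $d\in\cD$, by the parity theorem of Monsky \cite{Mo}.

\begin{theorem}[Smith]\label{T:smith}
For every $\eta>0$ there is an integer $e$ such that $2^e$ kills
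$\Sel_{2^\infty}(A^d/\bQ)$ for all $d\in\cD$ outside a set of upper
density at most $\eta$.
\end{theorem}

\begin{proof}
The two division fields are distinct and non-trivial, so
\cite[Theorem 1.4]{S2} applies to both $A$ and $A_0$. Every $d$ is
favoured, in Smith's sense, for one of them. Among the favoured twists
of either curve, the sequence of $2^k$-Selmer ranks has a limiting
probability distribution, supported on the sequences that are
eventually $0$ or eventually $1$. Finitely many sequences therefore
account for all but an arbitrarily small proportion of $d$. Those that
are eventually $1$ do not occur in $\cD$, by parity. The others bound
the exponent of the Selmer group of $A^d$ or $A_0^d$, and hence of
both.
\end{proof}

\begin{definition}
We call $d\in\cB$ \emph{$e$-tight} if the following hold.

(T1) $\|z\|\leq2^e\max(\|\Delta_dz\|,\|\Lambda_dz\|)$ for all $z\in Z$.

(T2) Every $x\in V^\Sigma$ equals $\Delta_dz$ for some $z$ with
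$\|z\|\leq2^e\|x\|$. \qed
\end{definition}

Both conditions survive perturbations of $\Delta_d$ and $\Lambda_d$ of
norm less than $2^{-e}$.

\begin{lemma}\label{L:tight}
If $2^e$ kills $\Sel_{2^\infty}(A^d/\bQ)$, then $d$ is $(e+C)$-tight for
an absolute constant $C$. Conversely, if $d$ is $e$-tight for some $e$,
then this Selmer group is finite.
\end{lemma}

\begin{proof}
Choose $C$ so that $2^C$ kills $A^d(\bQ_2)[2^\infty]$ for all
$d\in\cD$. Suppose that $\|\Delta_dz\|\leq1$. Then $z$ modulo $T$ is a
cocycle of $G$ with values in $A^d[2^\infty]$. It is a coboundary at
$\infty$ and at the primes dividing $7d$, and it is unramified at the
other odd primes. So it satisfies the Selmer conditions away from $2$.

If also $\|\Lambda_dz\|\leq1$, then it vanishes on $G_2$. Hence
$2^ez-\partial x$ takes values in $T$ for some $x\in V$. The class of
$x$ modulo $T$ is fixed by $G_2$, so $\|x\|\leq2^C$. This proves (T1).

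By Lemma \ref{L:line} the kernel of $\Delta_d$ has dimension three, so
$\Delta_d$ is surjective. Again let $\|\Delta_dz\|\leq1$. By local
duality, $H^1(\bQ_2,A^d)[2^\infty]$ is the sum of $\bQ_2/\bZ_2$ and a
group killed by $2^C$, and $\bQ_2\zeta$ maps onto its divisible part.
Thus $2^C(z-\mu z_d)$ defines a Selmer class for some $\mu\in\bQ_2$. It
follows that $\|z-\mu z_d-\partial x\|\leq2^{e+C}$ for some $x$, which
proves (T2).

Finally, (T1) implies that $H^1(\bQ,V_2(A^d))$ injects into the local
cohomology at $2$. The Selmer corank is then at most one, and so it is
zero by parity.
\end{proof}

\section{Ramification of cocycles}\label{S:ram}

The Tate modules of $A$ and $A_0$ give a chain of stable lattices $L_s$
($s\in\bZ$) in $V$, with $[L_s:L_{s+1}]=2$ and $L_{s+2}=2L_s$. We allow
two numberings: either $L_0=T$ or $L_{-1}=T$. For any $d$, an element
$g$ acts on $L_s/L_{s+2}$ as $1+\ve_s(g)\nu$. Here $\nu$ is the
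endomorphism with kernel and image $L_{s+1}/L_{s+2}$, we have
$\ve_{s+2}=\ve_s$, and $\ve_0,\ve_1$ are the characters of
$\bQ(\sqrt{\pm7})$ in some order. Put
$$
\cI_{st}:=\{i\in\cI:\ \ve_0(\ell_i)=s,\ \ve_1(\ell_i)=t\}
\qquad(s,t\in\bF_2).
$$
Each of these sets has $(1/4+o(1))n$ elements.

\begin{definition}
A \emph{frame of size $m$} for $d\in\cB$ consists of a numbering of the
chain, an integer $j\geq2$, a global cocycle $\phi=z+\epsilon\tz$ for
$\rho_d$ with values in $\bL:=L_0\oplus\epsilon L_{-j}$, and a set
$I=\{a,b\}\sqcup M\subset\cI$ with $|M|=m$. We require that $b$ be high,
that the other members of $I$ be low, and that

(F1) $z(\tau_a)\notin L_1$ and $\tz(\tau_a)\in L_{1-j}$;

(F2) $z(\tau_b)\in L_1$ and $\tz(\tau_b)\notin L_{1-j}$;

(F3) $\phi(\tau_i)\in2\bL$ for all $i\in M$. \qed
\end{definition}

\begin{proposition}\label{P:frame}
Fix $e$ and $m$. With $o(|\cB|)$ exceptions, every $e$-tight $d\in\cB$
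has a frame of size $m$ with $j\leq2e+4$.
\end{proposition}

\begin{proof}
\emph{Step 1: local equations.} Let $z+\epsilon\tz$ be a global cocycle
for $\rho_d$. For $i\in\cI$, write $\sigma=\sigma_i(d)$ and
$\tau=\tau_i$. The vanishing of \eqref{E:defect} says that
\begin{equation}\label{E:loc}
2z(\sigma)=(1-\sigma)z(\tau),\qquad
2\tz(\sigma)=(1-\sigma)\tz(\tau)-\kappa(\sigma)\sigma z(\tau).
\end{equation}
Suppose that $z$ takes values in $L_0$. Its reduction modulo $L_1$ is a
character $\beta:F_0\to\bF_2$; put $\beta_i=\beta(\tau_i)$. The first
equation gives
\begin{equation}\label{E:supp}
\beta_i=0\quad\text{if }\ve_0(\ell_i)=1 .
\end{equation}

Now suppose that $\ve_1(\ell_i)=0$. If $\beta_i=0$, the same equation
gives $\beta(\sigma)=0$. If $\beta_i=1$, then $i\in\cI_{00}$, so
$(1-\rho(\sigma_{\ell_i}))/2$ preserves every $L_s$. It acts on
$L_0/L_1$ by a scalar $\theta(\ell_i)$, and
$\beta(\sigma)=\theta(\ell_i)+\chi_d(\sigma)$. Let $a_{ik}\in\bF_2$ be
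the Legendre symbol $(\ell_k/\ell_i)$. In both cases we obtain
\begin{equation}\label{E:sys}
\sum_{k\in\cI\setminus\{i\}}(\beta_i+\beta_k)a_{ik}=f_i(\ell_i)
\quad\text{if }\ve_1(\ell_i)=0,
\end{equation}
where the function $f_i$ is determined by $\cB$ and $\beta$.

Suppose in addition that $\tz$ takes values in $L_{-j}$ with $j\geq2$.
Its reduction modulo $L_{1-j}$ is again a character $\tb$. The last
term of \eqref{E:loc} lies in $2L_{-j}$. Its class modulo $2L_{1-j}$ is
$\kappa(\sigma)\beta_i$ if $j=2$, and is zero otherwise. Hence $\tb$
satisfies conditions of the form \eqref{E:supp} and \eqref{E:sys}, with
$\ve_j,\ve_{j+1}$ in place of $\ve_0,\ve_1$. Given $\beta$ and $\tb$,
only three systems of equations arise as $j$ varies.
\smallskip

\emph{Step 2: counting solutions.} Fix $h\in\{1,2\}$ and an $h$-tuple,
$\beta$ or $(\beta,\tb)$, of characters of $F_0$ satisfying the
conditions \eqref{E:supp}. Let $u_i\in\bF_2^h$ be its value at
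$\tau_i$. Call the tuple \emph{independent} if the $u_i$, for
$i\in\cI$, span $\bF_2^h$. We claim that an independent tuple solves
its equations \eqref{E:sys} for a proportion at most $2^{-hn/2+o(n)}$
of $d\in\cB$.

Choose $k_0\in\cI_{11}$, so that $u_{k_0}=0$, and choose
$k_1,\dots,k_h$ whose values form a basis. Discard the equations with
these indices. There remain $hn/2+o(n)$ equations. For any other $i$,
the vectors $u_i+u_{k_s}$ ($0\leq s\leq h$) span $\bF_2^h$. So every
non-trivial linear combination of the remaining equations involves some
symbol $a_{ik_s}$, and it does not involve $a_{k_si}$. Fix all primes
other than $\ell_i$ and $\ell_{k_s}$, and use the bilinear estimate
$$
\sum_{\ell\leq y}\sum_{\ell'\leq y'}c_\ell c'_{\ell'}
\Bigl(\frac{\ell'}{\ell}\Bigr)\ll yy'\min(y,y')^{-1/3}
\qquad(|c_\ell|,|c'_{\ell'}|\leq1)
$$
for sums over odd primes \cite[Lemma 15]{FK}. The sign attached to the
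combination then has mean $O(\exp(-n^9))$ on $\cB$. The claim follows
by orthogonality of characters.

There are $2^{hn/2+o(n)}$ tuples satisfying \eqref{E:supp}. Let
$\cJ\subset\cI$ be a set of $\gg n$ indices at which \eqref{E:supp}
imposes nothing, and fix $u\in\bF_2^h$. The tuples with $u_i\neq u$ for
all $i\in\cJ$ form a proportion at most $(3/4)^{|\cJ|}$ of the total.
Hence, for all but $o(|\cB|)$ values of $d$, every independent solution
takes the value $u$ on $\cJ$. In particular we may assume the
following, for both numberings.

(i) An independent solution $\beta$ is non-zero at some index in
$\cI_{01}$, and at some $i\in\cI_{00}$ with $\ell_i\equiv5\pmod8$.

(ii) An independent solution $(\beta,\tb)$ takes the value $(1,0)$ at a
low index and the value $(0,1)$ at a high index.
\smallskip

\emph{Step 3: small conductors.} We may also assume, for both
numberings:

(iii) A quadratic character of conductor dividing $56d_0$ that vanishes
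at $\ell_i$ for all $i\in\cI_{10}$ is equal to $0$ or $\ve_1$.

For characters modulo $56$ this follows from Lemma \ref{L:box}(b). Any
other character vanishes on a proportion $1/2+o(1)$ of each high $P_i$,
by Lemma \ref{L:box}(a),(c) and the prime number theorem for
progressions. There are $2^{o(n)}$ such characters and $\gg n$ high
indices in $\cI_{10}$, so (iii) fails for $o(|\cB|)$ values of $d$.
\smallskip

\emph{Step 4: construction.} Let $d$ be $e$-tight and satisfy
(i)--(iii). In the class of $z_d$, choose a cocycle with values in the
smallest possible lattice of the chain. After scaling and choosing the
numbering, we obtain a cocycle $z$ for which this lattice is $L_0$. The
coboundary of an element of $L_{-1}\setminus L_0$ reduces to $\ve_1$,
so $\beta\notin\{0,\ve_1\}$ by minimality. By Step 1 and (iii), $\beta$
is independent.

By (T2), $z$ extends to a global cocycle $z+\epsilon\tz$ such that
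$\tz$ takes values in $L_{-2e-4}$. If an extension has $\tz$ with
values in $L_{-j}$, apply \eqref{E:loc} at the second index in (i).
There $\kappa(\sigma)$ is odd, so $z(\tau)\in L_{2-j}$, and therefore
$j\geq2$. Choose an extension with $j$ minimal. As before,
$\tb\notin\{0,\ve_{j+1}\}$.

The character $\tb$ cannot vanish at every $\tau_i$ with $i\in\cI$. For
if it did, \eqref{E:loc} would give $\tb(\sigma_i(d))=0$ whenever
$(\ve_j,\ve_{j+1})(\ell_i)=(1,0)$; when $j=2$ we use here that
$\beta_i=0$ at these indices. This contradicts (iii). Nor can $\tb$
agree with $\beta$ at every such $\tau_i$. If $j$ is even, this follows
by applying the last argument to the extension given by
$\tz-2^{-j/2}z$. If $j$ is odd, then $\tb$ vanishes on $\cI_{01}$ and
$\beta$ does not. Thus $(\beta,\tb)$ is independent, and (ii) provides
$a$ and $b$.

Finally, put $\phi=z+\epsilon\tz$. For $i\in\cI_{11}$ we have
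$\phi(\tau_i)\in L_1\oplus\epsilon L_{1-j}$. Choose a set $M$ of $m$
low indices in $\cI_{11}$ at which these values are congruent modulo
$2\bL$, and let $x$ be one of the values. The coboundary
$\partial(x/2)$ takes values in $\bL$, and equals $-x$ at each $\tau_i$
with $i\in\cI$. Adding it to $\phi$ gives (F3) and preserves (F1) and
(F2).
\end{proof}

\section{The variation of the regulator}\label{S:var}

Fix $e$ and put $m_0:=2e+4$. Two members of $\cB$ have the same
\emph{type} if their maps $\Delta$, $\Delta'$ and $\Lambda$ differ by
at most $2^{-m_0}$ in norm. There are $\exp(O_e(n^2))$ types.

Let $\cT$ be a type containing an $e$-tight element $d_1$ that has a
frame with $j\leq2e+4$. All members of $\cT$ are then $e$-tight. Write
the cocycle of the frame as $z+\epsilon\tz$, with
$z=\mu z_{d_1}+\partial x$, and put
$$
z^d:=\mu z_d+\partial x\qquad(d\in\cT).
$$
These cocycles have the same restriction to $G_2$. Thus
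$\Lambda_dz^d=\Lambda_{d'}z^{d'}$, and (T1) gives
\begin{equation}\label{E:close}
\|z^d-z^{d'}\|\leq2^e\max(\|\Delta_d-\Delta_{d'}\|,
\|\Lambda_d-\Lambda_{d'}\|)\,\|z^d\|.
\end{equation}
In particular $\|z^d-z\|\leq2^{e-m_0}$. Since $\|\tz\|\leq2^{e+2}$, it
follows that $\|\Delta_d\tz+\Delta_d'z^d\|\leq2^{e+2-m_0}$. By (T2)
there is a global cocycle $\phi^d=z^d+\epsilon\tz^d$ with
$\|\tz^d-\tz\|\leq1/4$. The $\phi^d$ are congruent modulo $2\bL$. They
are therefore frames with the same $j$ and $I$.

Let $\omega_0\in\{\omega,\omega/2\}$ be unimodular on $L_0$, so that
\begin{equation}\label{E:pair}
\omega_0(L_s,L_t)=2^{\lfloor(s+t)/2\rfloor}\bZ_2 .
\end{equation}
In this section we define $H$, $W_z$ and the pairing with $W_z^*$ using
$\omega_0$. Put $f:=\lceil j/2\rceil\geq1$ and
$\alpha:=\mu^2\omega_0/\omega$. The class of $\mu\zeta$ comes from
$H^1(G_2,T)$, so $|\alpha|$ is bounded by an absolute constant.
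Conjugating $(\alpha t_d,\mu z_d)\cdot\rho_d$ by $(0,-x)$ gives a
Heisenberg lift $\pi_d$ of $z^d$, and
\begin{equation}\label{E:at2}
\pi_d(g)\pi_{d'}(g)^{-1}=(\alpha(t_d-t_{d'})(g),\,0)\qquad(g\in G_2).
\end{equation}
We also regard $\pi_d$ as a homomorphism on $F_0$, through $p_d$.

Suppose that $m=|M|\geq m_0$. Put $Y_v:=\tau_v-1$, so that
$\bZ_2[[F_0]]$ is the ring of non-commuting power series in the $Y_v$.
Let $\fm$ be its maximal ideal. Fix $N$ sufficiently large in terms of
$m$. Since $\fm^r$ kills the reduction modulo $2$ of an $F_0$-lattice
of rank $r$, elements of $\fm^N$ can be ignored in all the congruences
below.

A \emph{slice} of $\cB$ is obtained by fixing $\ell_i$ for all
$i\notin I$. Let $w$ be one of the symbols $\sigma_v$ or $\gamma_k$,
and let $i\in I$ with $w\neq\sigma_i$. Then the class
\begin{equation}\label{E:cell}
w(d)\ \text{ in }\ \bZ_2[[F_0]]/(\fm^N,Y_i)
\end{equation}
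does not depend on $\ell_i$. A \emph{cell} is a maximal subset of a
slice on which all the classes \eqref{E:cell} are constant. A slice
contains $\exp(O_m(n^N))$ cells.

Call a monomial \emph{complete} for $w$ if it contains every $Y_i$ with
$i\in I$ and $w\neq\sigma_i$. If $d$ and $d'$ lie in one cell, then
$w(d')-w(d)$ is a combination of complete monomials modulo $\fm^N$. A
cocycle $z$, extended linearly, satisfies
\begin{equation}\label{E:mon}
z(Y_{v_1}\cdots Y_{v_s})=Y_{v_1}\cdots Y_{v_{s-1}}z(\tau_{v_s}),
\end{equation}
and each $Y_i$ with $i\in I$ acts on $V[\epsilon]$ as $-2$. A complete
monomial contains at least $m+1$ such letters. Hence $\Delta$,
$\Delta'$ and $\Lambda$ vary by at most $2^{-m}$ on a cell. So $\cT$ is
a union of cells, and on each of them \eqref{E:close} gives
\begin{equation}\label{E:close2}
\|z^d-z^{d'}\|\leq2^{e-m}.
\end{equation}

We now define the symbol that governs the regulator. Put $U:=L_0/2L_0$
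and
$$
U_M:=U\otimes\bF_2[x_i:i\in M]/(x_i^2:i\in M).
$$
Let $\tau_i$ act on $U_M$ as $1+x_i$ for $i\in M$, and let the other
generators of $F_0$ act through $U$. Let $D:F_0\to U_M$ be the cocycle
that sends $\tau_a$ to $z^d(\tau_a)\otimes1$ and the other generators
to zero. Write $D^{\tp}$ for its coefficient of $\prod_{i\in M}x_i$. By
(F2),
$$
\lambda(u):=2^f\omega_0(u,\tz^d(\tau_b))\bmod2
$$
is a non-zero linear form on $U$. Neither $D$ nor $\lambda$ depends on
$d\in\cT$. For $d\in\cB$ we set
$$
\Phi(d):=\lambda(D^{\tp}(\sigma_b(d)))\in\bF_2 .
$$

\begin{lemma}\label{L:est}
Let $d,d'$ lie in one cell of $\cT$, and put
$\delta_v:=\delta_v^{d'}(z^d)$.

(a) We have $\delta_v\in2^{m+1}L_0$ for $v\notin I$,
$\delta_i\in2^mL_0$ for $i\in I$, and $\delta_a\in2^mL_1$. Moreover
$$
2^{-m}\delta_b\equiv D^{\tp}(\sigma_b(d'))-D^{\tp}(\sigma_b(d))
\pmod{2L_0}.
$$

(b) For each $k$,
$\pi_d(\gamma_k(d'))\pi_d(\gamma_k(d))^{-1}\in2^m\bZ_2\times2^{m+1}L_0$.
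\end{lemma}

\begin{proof}
Write $z=z^d$.

(a) Deleting all the $\tau_i$, $i\in I$, from a word changes its image
under $\rho_0$ by a sign, which is determined by the coefficients of
the monomials $Y_i$. For $\sigma_v(d)$, the shortened word modulo
$\fm^N$ and the sign are both constant on a cell. So the second term of
\eqref{E:defect} is constant on the cell modulo $2^{m+1}L_0$. As
$\delta_v^d(z)=0$, we get
$$
\delta_v\equiv z(\sigma_v(d')-\sigma_v(d))\pmod{2^{m+1}L_0}.
$$
The first two claims follow from \eqref{E:mon}. So does the third,
because $z(\tau_i)\in L_1$ for $i\in I\setminus\{a\}$.

Consider a monomial that is complete for $\sigma_b$. By (F3), its value
under $z$ lies in $2^{m+1}L_0$ unless it ends in $Y_a$ and the
preceding letters consist of each $Y_i$ ($i\in M$) exactly once,
together with letters among $Y_\infty,Y_2,Y_7$. The map $D^{\tp}$ also
vanishes unless the monomial has this shape. On monomials of this
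shape, $2^{-m}z$ and $D^{\tp}$ agree modulo $2$.

(b) For a function $\varphi$ on $F_0$, write
$[\varphi]:=\varphi(\gamma_k(d'))-\varphi(\gamma_k(d))$. We have
$[\rho_0]=0$ because $d\equiv d'\pmod8$, and $[z]\in2^{m+1}L_0$ by
\eqref{E:mon}. It therefore suffices to show that $[t]\in2^m\bZ_2$,
where $t$ is the central coordinate of $\pi_d$.

Let $\Theta:F_0\to L_0\otimes L_0$ vanish on the generators and satisfy
$$
\Theta(gh)=\Theta(g)+g\Theta(h)+z(g)\otimes gz(h).
$$
It is a matrix entry of the representation of $F_0$ on
$(L_0\otimes L_0)\oplus L_0\oplus\bZ_2$ given by
$$
g(B,u,c)=(gB+z(g)\otimes gu+c\,\Theta(g),\ gu+cz(g),\ c).
$$
By (F3), each $\tau_i$ with $i\in M$ acts trivially modulo $2$. Hence
$[\Theta]$ is divisible by $2^m$.

Let $\Theta^{\mathrm{tr}}$ be the transpose of $\Theta$. Then
$\Theta+\Theta^{\mathrm{tr}}-z\otimes z$ is a cocycle with values in
$L_0\otimes L_0$, on which the $\tau_i$ with $i\in I$ act trivially.
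This cocycle kills the complete monomials. So
$[\Theta]+[\Theta]^{\mathrm{tr}}$ is divisible by $2^{m+1}$. Thus
$2^{-m}[\Theta]$ is symmetric modulo $2$, and
$\omega_0([\Theta])\in2^{m+1}\bZ_2$.

Finally, $t-\frac12\omega_0(\Theta)$ is a cocycle with values in
$\bQ_2(1)$. For $i\in I$ we have $t(\tau_i)=0$, since $\pi_d(\tau_i)$
has finite order and $\rho_0(\tau_i)=-1$. The cocycle therefore factors
through the quotient of $F_0$ by these $\tau_i$. In that quotient
$\gamma_k(d)$ and $\gamma_k(d')$ coincide. Hence
$[t]=\frac12\omega_0([\Theta])\in2^m\bZ_2$.
\end{proof}

\begin{proposition}\label{P:var}
If $d$ and $d'$ lie in one cell of $\cT$, then
$$
\alpha(\cR(d)-\cR(d'))\equiv2^{m-f}(\Phi(d)-\Phi(d'))
\pmod{2^{m-f+1}\bZ_2}.
$$
\end{proposition}

\begin{proof}
Write $\pi=\pi_d$ and $\pi'=\pi_{d'}$, as homomorphisms on $F_0$.
Consider the subgroups
$$
H_1:=\bQ_2\times2^{m-e-1}T,\qquad
H_0:=2^{m-f+1}\bZ_2\times2^{m+1}L_0
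$$
of $H$. Both are stable under conjugation by $\pi'$. Since $m\geq2e+4$,
the form $\frac12\omega_0$ takes values in $2^m\bZ_2$ on $2^{m-e-1}T$.
So $H_1/H_0$ is abelian, and is a subquotient of the $G$-module
$W_{z^{d'}}$. By \eqref{E:pair}, it pairs with the lattice
$L_{-j}\oplus\bZ_2\subset W^*_{z^{d'}}$ into
$(\bQ_2/2^{m-f+1}\bZ_2)(1)$. The cocycle $(\phi^{d'})^\dagger$ takes
values in this lattice.

By \eqref{E:close2}, $\xi(g):=\pi(g)\pi'(g)^{-1}$ lies in $H_1$. It
defines a cocycle with values in $H_1/H_0$, which we pull back to $F$
by $p_{d'}$. We shall check that it kills the relations \eqref{E:rel},
and compute the local invariants of $\xi\cup(\phi^{d'})^\dagger$.

At a prime not dividing $14d'$, both cocycles are unramified. The
relation holds and the invariant is zero.

At $\infty$, both $\pi(\tau_\infty)$ and $\pi'(\tau_\infty)$ are
involutions, so the relation holds. The square root of
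$\xi(\tau_\infty)$ in $H$ lies in $H_1$ and conjugates the second
involution to the first. Hence $\xi$ is locally a coboundary, and the
invariant is zero.

Let $v\in\Sigma$, and put $\tau=\tau_v$ and $\sigma=\sigma_v(d')$. Let
$h=(0,(1-\tau)^{-1}z^d(\tau))$, and define $h'$ similarly using
$z^{d'}$. As $\pi(\tau)$ has finite order, we have
$$
\pi(\tau)=h\rho_0(\tau)h^{-1},\qquad
\pi(\sigma)=(*,\delta_v)\cdot h\rho_0(\sigma)h^{-1}.
$$
The same formulae hold for $\pi'$ and $h'$, with $0$ in place of
$\delta_v$. Also $hh'^{-1}\in H_1$. So $\xi$ differs by a coboundary
from a cocycle that is $0$ at $\tau$ and $(*,\delta_v)$ at $\sigma$.
By Lemma \ref{L:est}(a) and the inequality $f\geq1$,
$$
(\tau-1)(*,\delta_v)=
\bigl(\omega_0(z^{d'}(\tau),\tau\delta_v),\ (\tau-1)\delta_v\bigr)
\in H_0 .
$$
Hence the relation at $v$ holds and the local class of $\xi$ is
unramified. The invariant of the cup product of an unramified class
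with another class is, up to a unit, the pairing of the value of the
first at $\sigma$ with the value of the second at $\tau$. Since
$\kappa(\tau)=0$, it is a unit multiple of
$$
\omega_0(\delta_v,\tz^{d'}(\tau_v)).
$$
By Lemma \ref{L:est}(a) and \eqref{E:pair}, this lies in
$2^{m-f+1}\bZ_2$ for $v\neq b$. Here we use (F3) for $v\in M$ and (F1)
for $v=a$. For $v=b$ it is congruent to $2^{m-f}(\Phi(d)-\Phi(d'))$.

Thus $\xi$ is a cocycle of $G$. By Lemma \ref{L:est}(b) and
\eqref{E:at2}, it agrees with $(\alpha(t_d-t_{d'}),0)$ on the
generators $\gamma_k$, and hence on $G_2$. The invariant at $2$ is
therefore $\alpha(\cR(d)-\cR(d'))$. The sum of all the invariants is
zero, and this proves the proposition.
\end{proof}

\section{Equidistribution}\label{S:equi}

The symbol $\Phi$ depends on Frobenius elements, and not only on their
conjugacy classes. We therefore make a particular choice of
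decomposition groups.

\begin{lemma}\label{L:cheb}
Fix $C$, and let $X$ be large. There are a prime $\ell_X\nmid14$ and a
choice of the pairs $(\sigma_\ell,\tau_\ell)$ with the following
property. Let $\Gal(\cK/\bQ)$ be a quotient of $G$ of order at most
$C$, where $\cK$ has absolute discriminant at most $X_1^C$ and is
unramified at $\ell_X$. Then, for every high index $b$ and every
$g\in\Gal(\cK/\bQ)$, the proportion of $\ell\in P_b$ with
$\sigma_\ell|_\cK=g$ is $[\cK:\bQ]^{-1}+O_C(1/X_1)$.
\end{lemma}

\begin{proof}
An exceptional zero of $\zeta_\cK$ comes from a quadratic subfield
\cite[Theorem 3]{St}. By the Landau--Page theorem, at most one
quadratic field of discriminant at most $X_1^C$ in absolute value has a
real zero exceeding $1-c/\log X_1$, where $c=c(C)>0$. For large $X$
such a field is ramified at a prime not dividing $14$, which we take as
$\ell_X$. If there is no such field, any $\ell_X$ will do.

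The theorem of Lagarias and Odlyzko \cite{LO} gives the Chebotarev
count up to $y$ with error
$$
O_C\bigl(y^{1-c/\log X_1}+y\exp(-c'\sqrt{\log y})\bigr),
$$
provided that $\log y\gg_C(\log X_1)^2$. For $\log y\geq(\log X)^{1/2}$
this error is $O_C(y/X_1^2)$. Thus the conjugacy classes of the
$\sigma_\ell$, for $\ell$ in the interval of $P_b$, are equidistributed
in $\Gal(\cK(\mu_{56})/\bQ)$.

Now conjugate the pairs $(\sigma_\ell,\tau_\ell)$ by independent
Haar-random elements of $G$. For given $\cK$, $b$ and $g$, the
proportion in question has variance at most $1/|P_b|$. There are only
$X_1^{O_C(1)}$ such triples, and $|P_b|$ exceeds every fixed power of
$X_1$. By Chebyshev's inequality, some choice makes all these
proportions lie within $1/X_1$ of their means.

The means are as stated when $\cK\cap\bQ(\mu_{56})=\bQ$. In general the
class of $P_b$ modulo $56$ confines $\sigma_\ell$ to one coset of
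$\Gal(\cK/\cK\cap\bQ(\mu_{56}))$, and the argument gives
equidistribution on that coset, with the same error.
\end{proof}

Thus Lemma \ref{L:cheb} is to be read relative to the congruence
condition defining $P_b$: the element $g$ ranges over this coset, and
$[\cK:\bQ]$ is replaced by its size. All that we use is the following
consequence. \emph{If a function $\varphi:\Gal(\cK/\bQ)\to\{\pm1\}$ has
mean zero on every coset of the commutator subgroup, then the mean of
$\varphi(\sigma_\ell)$ over $\ell\in P_b$ is $O_C(1/X_1)$.}

\begin{proposition}\label{P:equi}
Choose the generators as in Lemma \ref{L:cheb}, with $C$ sufficiently
large in terms of $m$. Then every cell $\cC$ satisfies
$$
\Bigl|\sum_{d\in\cC}(-1)^{\Phi(d)}\Bigr|\ll_m
\exp(-(\log X)^{1/11})\prod_{i\in I}|P_i| .
$$
\end{proposition}

\begin{proof}
Identify the slice containing $\cC$ with $\prod_{i\in I}P_i$. The
indicator function of $\cC$ is $\prod_{i\in I}u_i$, where $u_i$ imposes
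the conditions \eqref{E:cell} for the index $i$. The function $u_i$ does
not depend on $\ell_i$. Let $S$ be the mean of $(-1)^\Phi\prod u_i$ on
the slice.

A \emph{cube} is a product $Q=\prod_{i\neq b}\{\ell_i^0,\ell_i^1\}$,
with $\ell_i^0,\ell_i^1\in P_i$ chosen independently. Apply the
Cauchy--Schwarz inequality once for each $i\in I\setminus\{b\}$,
removing $u_i$ at that step, as in the box norm inequality of
\cite{G}. This gives
\begin{equation}\label{E:cs}
|S|^{2^{m+1}}\leq\mathop{\mathbf E}_Q\Bigl[\prod_{y\in Q}u_b(y)\cdot
\mathop{\mathbf E}_{\ell\in P_b}(-1)^{\sum_{y\in Q}\Phi(y,\ell)}\Bigr].
\end{equation}
The cubes with some $\ell_i^0=\ell_i^1$, or containing $\ell_X$, form a
proportion $O_m(\max_i|P_i|^{-1})$ of the total. Fix any other cube on
which $u_b=1$.

Let $F$ act on $U_M$ so that, for $i\in M$, both $\tau_{\ell_i^0}$ and
$\tau_{\ell_i^1}$ act as $1+x_i$, while the other generators act through
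$U$. This action factors through $G$. Let $D_Q:F\to U_M$ be the cocycle
that sends $\tau_{\ell_a^0}$ and $\tau_{\ell_a^1}$ to $D(\tau_a)$ and
the other generators to zero.

Let $J\subseteq M$, $x_J=\prod_{i\in J}x_i$ and $g\in F$. The
coefficient of $x_J$ in $D(p_d(g))$ depends only on the coordinates of
$d$ in $J\cup\{a\}$. Expanding $g$ in monomials shows that the
coefficient of $x_J$ in $D_Q(g)$ is the sum of these coefficients over
a face of $Q$ in the directions $J\cup\{a\}$. In particular,
\begin{equation}\label{E:sum}
\sum_{y\in Q}\Phi(y,\ell)=\lambda(D_Q^{\tp}(\sigma_\ell)).
\end{equation}

We claim that $D_Q$ factors through $G$. It kills $\tau_\infty^2$, so we
must check that
$$
(1-\tau_\ell^\ell)D_Q(\sigma_\ell)+
(\sigma_\ell-1-\tau_\ell-\dots-\tau_\ell^{\ell-1})D_Q(\tau_\ell)=0
$$
for odd $\ell$. This is clear unless $\ell=7$ or $\ell$ occurs in $Q$.
Since $u_b=1$ on $Q$, the class of $\sigma_v(d)$ modulo $(\fm^N,Y_b)$
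is constant on $Q$ for $v\neq b$. So is $D(\sigma_v(d))$. Every face
just considered has an even number of vertices. Hence
$D_Q(\sigma_7)=0$. If $\ell=\ell_i^s$ with $i\in M$, the same reasoning
for $J\not\ni i$ gives $x_iD_Q(\sigma_\ell)=0$, as required.

If $\ell=\ell_a^s$, then $\tau_\ell$ acts trivially on $U_M$, and it is
enough to show that $\sigma_\ell$ does too. It acts trivially on $U$,
by (F1) and \eqref{E:supp}. For $i\in M$, the exponents of
$\tau_{\ell_i^0}$ and $\tau_{\ell_i^1}$ in $\sigma_\ell$ have the same
parity, again because $u_b=1$ on $Q$. This proves the claim.

The action and the cocycle $D_Q$ together cut out a field $\cK$ of
degree $O_m(1)$. It is ramified only at $2$, $7$, $\infty$ and the
primes of $Q$, so its discriminant is at most $X_1^{O_m(1)}$. Let $h$
be the iterated commutator of $\tau_{\ell_a^0}$ with the elements
$\tau_{\ell_i^0}$, $i\in M$. Then $h$ acts trivially on $U_M$, and
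$D_Q(h)=x_MD(\tau_a)$. By (F1), the vectors $z^d(\tau_a)$ and
$\tau_7z^d(\tau_a)$ span $U$. Replacing $h$ by $\tau_7h\tau_7^{-1}$ if
necessary, we may suppose that $\lambda(D_Q^{\tp}(h))=1$.

As $D_Q(hg)=D_Q(h)+D_Q(g)$, the function $(-1)^{\lambda(D_Q^{\tp}(g))}$
has mean zero on each coset of the commutator subgroup. By
\eqref{E:sum} and the consequence of Lemma \ref{L:cheb} stated above,
the inner mean in \eqref{E:cs} is $O_m(1/X_1)$. Every $P_i$ with
$i\in I$ has at least $\exp(\frac12(\log X)^{1/10})$ elements, and the
result follows.
\end{proof}

\section{Proof of Theorems \ref{T:A} and \ref{T:B}}\label{S:proof}

{\it Proof of Theorem \ref{T:B}.} By Theorem \ref{T:smith} and Lemma
\ref{L:tight}, we can choose $e=e(\eta)$ so that all but a proportion
$\eta+o(1)$ of $\cD\cap[1,X]$ is $e$-tight, whatever generators are
used. Put $m_0=2e+4$, and fix an integer $m_1>m_0$. For each box of
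Lemma \ref{L:box}, choose the generators so that Proposition
\ref{P:equi} holds for all $m\leq m_1$.

Call a type \emph{usable} if it contains an $e$-tight element that has
a frame of size $m_1$ with $j\leq2e+4$. By Proposition \ref{P:frame},
the usable types contain all but a proportion $\eta+o(1)$ of
$\cD\cap[1,X]$.

Let $\cT\subset\cB$ be usable. Shrinking $M$ gives frames of every size
$m\leq m_1$, with the same $\alpha$ and $f$. Let $N_m$ be the largest
number of $d\in\cT$ for which $\alpha\cR(d)$ lies in a single coset of
$2^{m-f}\bZ_2$. Suppose that $m_0\leq m<m_1$. By Proposition
\ref{P:var}, the elements belonging to such a coset form a union of
cells. On each of these cells, $\Phi(d)$ decides which of the two
cosets of $2^{m-f+1}\bZ_2$ contains $\alpha\cR(d)$. A slice has
$\exp(O_m(n^N))$ cells, so Proposition \ref{P:equi} gives
$$
N_{m+1}\leq\tfrac12N_m+O_{m_1}\bigl(\exp(-(\log X)^{1/12})|\cB|\bigr).
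$$
Hence $N_{m_1}\leq2^{m_0-m_1}|\cT|$, up to an error of the same size.
There are only $\exp(O_e(n^2))$ types, so the errors in a box add up to
$o(|\cB|)$.

Let $C_0$ be an absolute integer such that $|\alpha|\leq2^{C_0}$ for
every type, and put $k=m_1+C_0$. Multiplication by $\alpha$ carries a
coset of $2^k\bZ_2$ into a coset of $2^{m_1-f}\bZ_2$. So the $d$ of
usable type with $\cR(d)$ in a given coset of $2^k\bZ_2$ form a
proportion at most $2^{m_0+C_0-k}+o(1)$ of $\cD\cap[1,X]$. The set
$\Omega+2^k\bZ_2$ is a finite union of such cosets. The upper density
in the theorem is therefore at most
$$
\eta+2^{m_0+C_0}\vol(\Omega+2^k\bZ_2).
$$
Letting $m_1\to\infty$ gives the result, with $C_\eta=2^{m_0+C_0}$.
\qed
\medskip

{\it Proof of Theorem \ref{T:A}.} Take $\Omega=\{0\}$ in Theorem
\ref{T:B} and let $\eta\to0$. We find that, outside a set of density
zero, $\Sel_{2^\infty}(A^d/\bQ)$ is finite and $\cR(A^d)\neq0$.
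Burungale and Tian \cite[Theorem 1.1]{BT} prove, for every CM curve
$E/\bQ$ and every prime $p$, that finiteness of
$\Sel_{p^\infty}(E/\bQ)$ implies $L(E,1)\neq0$. Proposition
\ref{P:leading} therefore applies to these twists. It gives
$L_\fp^*(1)=0$ and
$$
(L_\fp^*)'(1)=c_\fp L_\fp(1)\cR(A^d)\neq0 .
$$
\qed

\begin{thebibliography}{Mor}

\bibitem[A1]{A1} A. Agboola, \emph{On Rubin's variant of the $p$-adic
Birch and Swinnerton-Dyer conjecture}, Compos. Math. \textbf{143}
(2007); arXiv:math/0602192.

\bibitem[A2]{A2} A. Agboola, \emph{On Rubin's variant of the $p$-adic
Birch and Swinnerton-Dyer conjecture II}, Math. Ann. \textbf{349}
(2011); arXiv:0907.4391.

\bibitem[AH]{AH} A. Agboola, B. Howard, \emph{Anticyclotomic Iwasawa
theory of CM elliptic curves}, with an appendix by K. Rubin, Ann. Inst.
Fourier \textbf{56} (2006).

\bibitem[BD]{BD} A. Burungale, D. Disegni, \emph{On the non-vanishing
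of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz
$p$-adic $L$-functions}, Ann. Inst. Fourier \textbf{70} (2020).

\bibitem[BT]{BT} A. Burungale, Y. Tian, \emph{A rank zero $p$-converse
to a theorem of Gross--Zagier, Kolyvagin and Rubin}, arXiv:2506.03465.

\bibitem[dS]{dS} E. de Shalit, \emph{Iwasawa theory of elliptic curves
with complex multiplication}, Academic Press, 1987.

\bibitem[FK]{FK} \'E. Fouvry, J. Kl\"uners, \emph{On the $4$-rank of
class groups of quadratic number fields}, Invent. Math. \textbf{167}
(2007).

\bibitem[G]{G} W. T. Gowers, \emph{Hypergraph regularity and the
multidimensional Szemer\'edi theorem}, Ann. of Math. \textbf{166}
(2007).

\bibitem[K]{K} H. Koch, \emph{Galois theory of $p$-extensions},
Springer, 2002.

\bibitem[LO]{LO} J. Lagarias, A. Odlyzko, \emph{Effective versions of
the Chebotarev density theorem}, in: Algebraic number fields, Academic
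Press, 1977.

\bibitem[Mo]{Mo} P. Monsky, \emph{Generalizing the Birch--Stephens
theorem. I. Modular curves}, Math. Z. \textbf{221} (1996).

\bibitem[Mor]{Mor} M. Morishita, \emph{Knots and primes}, Springer,
2012.

\bibitem[Mu]{Mu} K. M\"uller, \emph{The main conjecture for imaginary
quadratic fields for the split prime $p=2$}, arXiv:2002.05647.

\bibitem[N]{N} J. Nekov\'a\v{r}, \emph{On $p$-adic height pairings},
S\'eminaire de Th\'eorie des Nombres, Paris 1990--91, Birkh\"auser,
1993.

\bibitem[PR]{PR} B. Poonen, E. Rains, \emph{Random maximal isotropic
subspaces and Selmer groups}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem[R]{R} K. Rubin, \emph{$p$-adic $L$-functions and rational
points on elliptic curves with complex multiplication}, Invent. Math.
\textbf{107} (1992).

\bibitem[R1]{R1} K. Rubin, \emph{$p$-adic variants of the Birch and
Swinnerton-Dyer conjecture for elliptic curves with complex
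multiplication}, Contemp. Math. \textbf{165} (1994).

\bibitem[S1]{S1} A. Smith, \emph{The distribution of
$\ell^\infty$-Selmer groups in degree $\ell$ twist families I},
arXiv:2207.05674.

\bibitem[S2]{S2} A. Smith, \emph{The distribution of
$\ell^\infty$-Selmer groups in degree $\ell$ twist families II},
arXiv:2207.05143.

\bibitem[St]{St} H. M. Stark, \emph{Some effective cases of the
Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974).

\end{thebibliography}
\end{document}
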